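\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\vt}{\mathbf t}
\newcommand{\vp}{\mathbf p}
\newcommand{\vq}{\mathbf q}
\newcommand{\vv}{\mathbf v}
\newcommand{\fa}{\mathfrak a}
\newcommand{\vre}{\varepsilon}
\newcommand{\DI}{\mathrm{DI}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\vol}{\operatorname{vol}}

\title[Dirichlet's theorem on manifolds and fractals]{The sharp constant in Dirichlet's theorem on manifolds and self-similar fractals}
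\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kleinbock and Weiss showed that, for almost every point of a nondegenerate manifold or of a sufficiently regular fractal, Dirichlet's theorem cannot be $\vre$-improved along an unbounded set $\TT$ of weights if $\vre$ is small. We find the exact threshold for $\vre$, for every $\TT$. The result holds for all irreducible self-similar measures on $m\times n$ matrices and, when $\min(m,n)=1$, for all nondegenerate images of self-similar measures. No separation, rationality or extra smoothness is assumed. The threshold does not depend on the measure. It equals $1$ when $\TT$ drifts away from walls, and its infimum over all $\TT$ is $2^{\frac2{m+n}-1}$. The proof goes through an equidistribution theorem on the space of lattices.
\end{abstract}

\maketitle

\section{Introduction}

Fix $m,n\in\N$ and put $k=m+n$. Write $M_{m,n}$ for the real $m\times n$ matrices, and $\fa^+$ for the set of $\vt\in\R^k$ with positive coordinates and $t_1+\dots+t_m=t_{m+1}+\dots+t_k$. For a matrix $Y\in M_{m,n}$ with rows $Y_i$, consider the system
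\begin{equation}\label{eq:system}
\begin{cases}
|Y_i\vq-p_i|<\vre e^{-t_i},& i=1,\dots,m,\\
|q_j|<\vre e^{t_{m+j}},& j=1,\dots,n.
\end{cases}
\end{equation}
Call it \emph{solvable} if it has a nonzero solution $(\vp,\vq)\in\Z^m\times\Z^n$. By Dirichlet's theorem, in Minkowski's form, it is always solvable when $\vre>1$. Given an unbounded $\TT\subset\fa^+$, let $\DI_\vre(\TT)$ be the set of $Y$ for which \eqref{eq:system} is solvable for all $\vt\in\TT$ of large enough norm. One says that $\TT$ \emph{drifts away from walls} if $\min_it_i$ is unbounded on $\TT$.

Davenport and Schmidt \cite{DS1,DS2} began the metric study of these sets, in the case of equal weights. For general weights one has the following.

\begin{thm}[{\cite[Theorems 1.4 and 1.5]{KW}}]\label{thm:KW}
\textup{(a)} If $\TT$ drifts away from walls and $\vre<1$, then $\DI_\vre(\TT)$ is Lebesgue null.

\textup{(b)} Let $m=1$, let $\nu$ be a $D$-Federer measure on $\R^d$, and let $F$ be a continuous map to $\R^n$ such that $(F,\nu)$ is $(C,\alpha)$-good and nonplanar. Then $F_*\nu(\DI_\vre(\TT))=0$ for all unbounded $\TT$ and all $\vre<\vre_0(d,n,C,\alpha,D)$.
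\end{thm}

The main examples in (b) are nondegenerate manifolds and self-similar fractals with the open set condition. The constant is small: for the curve $(x,\dots,x^n)$ it is less than $2^{-n^2}$. Later work reached the range $\vre<1$ under further hypotheses.

For manifolds, Shah treated analytic curves, first with equal weights \cite{S2} and then for all $\TT$ on which the numbers $e^{t_2},\dots,e^{t_k}$ are integers \cite{S3}. He also showed that integrality cannot simply be dropped. Shah and Yang \cite{SY} relaxed analyticity to $C^{2n}$, or $C^{n+1}$ for equal weights. Shi and Weiss \cite{ShW} treated $C^2$ planar curves with equal weights.

For general self-similar measures, the case of equal weights is due to Simmons and Weiss \cite{SiW} when $\TT$ is the whole ray, and follows from work of B\'enard, He and Zhang \cite{BHZ} for its unbounded subsets. Shao \cite{Sh} extended the latter to $C^{1+\alpha}$ images in the same dimension. For arbitrary $\TT$ drifting away from walls, two special classes have been handled. Khalil, Luethi and Weiss \cite{KLuW} treat carpets, which are generated by rational maps with one contraction ratio and no rotations. Aggarwal and Gorodnik \cite{AG}, for weights in a closed subcone, and Zhang \cite{Z} treat products of measures on the line.

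We remove these restrictions for self-similar measures and nondegenerate manifolds together. In this paper a \emph{self-similar measure} is a probability measure $\nu=\sum_{a\in\Sigma}p_a(\phi_a)_*\nu$ on $\R^d$ whose support lies in no affine hyperplane, where $\Sigma$ is finite, $p_a>0$, and the $\phi_a$ are contracting similarities. Overlaps, rotations and unequal ratios are allowed. Lebesgue measure on a cube is an example. As in \cite{KM}, a map to $\R^n$ is \emph{nondegenerate} at a point if, for some $\ell$, it is $C^\ell$ nearby and its partial derivatives of orders $1,\dots,\ell$ at the point span $\R^n$.

Call a measure $\mu$ on $M_{m,n}$ \emph{admissible} if $\mu=F_*(\nu|_{\mathcal O})$, where $\nu$ is self-similar, $\mathcal O\subset\R^d$ is open, $F:\mathcal O\to M_{m,n}$ is continuous, and one of the following holds:
\begin{itemize}
\item[(A)] $\min(m,n)=1$, and $F$ is nondegenerate at $\nu$-a.e.\ point of $\mathcal O$;
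\item[(B)] $F$ is $C^1$, and its derivative is onto at $\nu$-a.e.\ point of $\mathcal O$.
\end{itemize}
Thus (B) includes every self-similar measure on $M_{m,n}$. Case (A) includes Lebesgue measure on pieces of any nondegenerate manifold, and also, for instance, the image of the Cantor measure on a parabola.

\begin{thm}\label{thm:constants}
Let $\mu$ be admissible. Then $\mu(\DI_\vre(\TT))=0$ if either
\begin{itemize}
\item[(a)] $\TT$ drifts away from walls and $\vre<1$, or
\item[(b)] $\TT$ is unbounded and $\vre<2^{2/k-1}$.
\end{itemize}
Neither constant can be increased.
\end{thm}

This follows from a statement which is sharp for each $\TT$. Let $\vre(\TT)\le1$ be the infimum of those $\vre$ for which there is $T$ such that \eqref{eq:system} is solvable for \emph{every} $Y$ and every $\vt\in\TT$ with $\|\vt\|>T$. Trivially $\DI_\vre(\TT)=M_{m,n}$ for $\vre>\vre(\TT)$. An explicit formula for $m=1$ is given in \S\ref{ss:oneform}.

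\begin{thm}\label{thm:main}
For every admissible $\mu$, every unbounded $\TT\subset\fa^+$ and every $\vre<\vre(\TT)$, one has $\mu(\DI_\vre(\TT))=0$.
\end{thm}

Some structure on $\mu$ is needed: the conclusion fails for certain measures allowed in Theorem \ref{thm:KW}(b), see \S\ref{ss:friendly}. We make no claim at $\vre=\vre(\TT)$. Unlike \cite{BHZ,Sh,AG,Z}, we obtain no rate of equidistribution, and we do not cover the infinite systems of \cite{BHZ} or the self-affine products of \cite{Z}.

In \S\ref{s:equi} we reduce Theorem \ref{thm:main} to an equidistribution theorem, whose proof has two parts. In \S\ref{s:limits} we show that limit measures avoid proper rational subgroups, by the linearization method of Dani and Margulis \cite{DM}. Since the subgroups in question contain transvections, only functions linear in the minors of $Y$ have to be controlled. This is why no extra smoothness is needed. In \S\ref{s:rigid} we produce unipotent invariance. The argument descends from Ratner's shearing \cite{R1} and the exponential drift of Benoist and Quint \cite{BQ}, which was brought to fractals in \cite{SiW}. We apply it to a measure that records all scales of the fractal at once. This avoids averaging over $\TT$, and needs no compatibility between the weights and the similarities. Theorem \ref{thm:constants} is derived in \S\ref{s:examples}.

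\section{Theorem \ref{thm:main} and equidistribution}\label{s:equi}

\subsection{Good functions on self-similar sets}
For a finite word $w=a_1\cdots a_j$ in $\Sigma$, put $|w|=j$, $\phi_w=\phi_{a_1}\circ\dots\circ\phi_{a_j}$ and $p_w=p_{a_1}\cdots p_{a_j}$. Let $L_w$ be the linear part of $\phi_w$ and $\rho_w$ its ratio, and put $\rho=\min_a\rho_a$. Let $\K$ be the support of $\nu$, let $\PP$ be the Bernoulli measure on $\Sigma^\N$, and let $\pi:\Sigma^\N\to\K$ be the coding map, so that $\nu=\pi_*\PP$. After a change of coordinates, $0\in\K$ and each $\phi_a$ maps the closed Euclidean unit ball $B$ into itself.

\begin{lem}\label{lem:null}
If $f$ is $C^1$ on an open subset of $\R^d$, then $\nu\{f=0,\nabla f\ne0\}=0$. Hence a nonzero analytic function on a connected open set has a $\nu$-null zero set.
\end{lem}

\begin{proof}
Let $E$ be a compact subset of $\{f=0,\nabla f\neq0\}$. Choose $c>0$ so that $\K$ lies in the $3c$-neighborhood of no hyperplane, and $j$ so that $\phi_v\K$ has diameter less than $c$ when $|v|=j$. For all long $w$, Taylor's formula puts $\K\cap\phi_w^{-1}E$ in the $c$-neighborhood of a hyperplane. So $\phi_{wv}\K$ misses $E$ for some $v$ of length $j$, and therefore $\PP(\pi^{-1}E)=0$. For the second claim, apply the first to all partial derivatives.
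\end{proof}

Put $\|f\|_\K=\max_\K|f|$ and $\|f\|_w=\|f\circ\phi_w\|_\K$. By the lemma, $\|\cdot\|_\K$ is a norm on polynomials. From now on we call $f\in C(\K)$ \emph{$(C,\alpha)$-good} if
\[
\nu\{s:|f(\phi_ws)|<\epsilon\|f\|_w\}\le C\epsilon^\alpha\qquad\text{for all words $w$ and all $\epsilon>0$}.
\]
This is the notion of \cite{KM,KLW}, with cylinders in place of balls. It follows directly from the definition that good functions satisfy
\begin{equation}\label{eq:good}
\|f\|_{wa}\gg\|f\|_w\quad(a\in\Sigma),\qquad \|f_1f_2\|_w\gg\|f_1\|_w\|f_2\|_w,
\end{equation}
and that $f_1f_2$, $\max(|f_1|,|f_2|)$ and functions comparable to $|f|$ are again good. All the constants are controlled by the original ones, and are unchanged by scaling the functions.

\begin{lem}\label{lem:good}
For each $\ell$ there are $C,\alpha>0$ and $0<c<1/4$ with the following property. Let $f\in C(\K)$, and suppose that for every $w$ there is a polynomial $T$ of degree at most $\ell$ with $\|f\circ\phi_w-T\|_\K\le c\|T\|_\K$. Then $f$ is $(C,\alpha)$-good.
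\end{lem}

\begin{proof}
Choose $j$ so that each $T$ of degree at most $\ell$ varies by at most $\|T\|_\K/4$ on each $\phi_v\K$ with $|v|=j$. Choose $c<1/4$ so that $\|T\|_v\ge4c\|T\|_\K$ for these $T$ and $v$. Then, for any $w$, we have $\|f\|_{wv}\ge c\|f\|_w$ for all $v$ of length $j$. For at least one $v$, chosen so that $\phi_v\K$ contains a maximum point of $|T|$, we even have $|f|\ge c\|f\|_w$ throughout $\phi_{wv}\K$. Reading $N$ successive blocks of $j$ letters gives
\[
\nu\{s:|f(\phi_ws)|<c^N\|f\|_w\}\le(1-\min_ap_a^j)^N.\qedhere
\]
\end{proof}

\subsection{Regular maps}
Let $\mathcal E$ be the space of functions on $M_{m,n}$ spanned by $1$ and the minors of all orders. For subspaces $E,E'$ of Euclidean spaces, $\Hom(E',E)$ denotes the matrices which have image in $E$ and vanish on $E'^\perp$. A $C^1$ map $F$ from a neighborhood of $B$ to $M_{m,n}$ is \emph{regular} if:
\begin{itemize}
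\item[(R1)] there are $C,\alpha$ such that $f\circ F$ is $(C,\alpha)$-good for all $f\in\mathcal E$;
\item[(R2)] $\|f\circ F\|_\K>0$ for all nonzero $f\in\mathcal E$;
\item[(R3)] at every point of $B$, the derivative of every submatrix of $F$ has image of the form $\Hom(E',E)\ne0$.
\end{itemize}
By \eqref{eq:good}, each $F\circ\phi_w$ is then regular, with the same $C,\alpha$.

\begin{lem}\label{lem:regular}
Under \textup{(A)} or \textup{(B)}, $\nu$-a.e.\ $s_0\in\mathcal O$ has a neighborhood such that $F\circ\phi_w$ is regular whenever $\phi_wB$ lies in it.
\end{lem}

\begin{proof}
Below, $o(\cdot)$ is uniform in $f$ and $w$ as the neighborhood shrinks.

In case (A), $\mathcal E$ consists of the affine functions. If $F$ is nondegenerate at $s_0$, then $\max_{|\beta|\le\ell}|\partial^\beta(f\circ F)|\gg1$ near $s_0$, uniformly over $f$ in the unit sphere of $\mathcal E$. So the degree $\ell$ Taylor polynomial $T$ of $f\circ F\circ\phi_w$ at $0$ has $\|T\|_\K\gg\rho_w^\ell$, while the remainder is $o(\rho_w^\ell)$. This gives (R2) and, by Lemma \ref{lem:good}, (R1). Since $F$ has one row or one column, (R3) only says that each entry of $F$ has nonzero gradient. Where such a gradient vanishes near $s_0$, some derivative of the entry of order less than $\ell$ vanishes and has nonzero gradient. By Lemma \ref{lem:null} this happens on a closed null set, which we discard.

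In case (B), let $DF(s_0)$ be onto. Put $Y_0=F(\phi_w0)$ and $D_w=\rho_w^{-1}DF(s_0)L_w$, so that $F(\phi_ws)=Y_0+\rho_w(D_ws+o(1))$. For $f\in\mathcal E$ put $h(Y)=f(Y_0+\rho_wY)$ and $T=h\circ D_w$. The maps $D_w$ lie in a compact set of surjections, so $\|T\|_\K\gg\|h\|$ for a fixed norm on polynomials. Also $\|f\circ F\circ\phi_w-T\|_\K=o(\|h\|)$. This gives (R1) and (R2), and (R3) is clear.
\end{proof}

\subsection{Lattices and uniform distribution}\label{ss:lattices}
For a lattice $x$, let $\delta(x)$ be the least supremum norm of a nonzero vector of $x$. Put
\[
\tau(Y)=\begin{pmatrix}1_m&Y\\0&1_n\end{pmatrix},\qquad g_\vt=\operatorname{diag}(e^{t_1},\dots,e^{t_m},e^{-t_{m+1}},\dots,e^{-t_k}).
\]
Then \eqref{eq:system} is solvable exactly when $\delta(g_\vt\tau(Y)\Z^k)<\vre$, so
\begin{equation}\label{eq:threshold}
\vre(\TT)=\limsup_{\vt\in\TT,\ \|\vt\|\to\infty}\ \sup_Y\delta(g_\vt\tau(Y)\Z^k).
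\end{equation}

Let $I\subset\{1,\dots,m\}$ and $J\subset\{m+1,\dots,k\}$ be nonempty. We regard them as sets of rows and columns of $Y$, and put $r=|I|+|J|$. Order the coordinates as follows: the rows outside $I$, then $I\cup J$, then the columns outside $J$. With respect to these three blocks, let
\[
Q=\begin{pmatrix}1&*&*\\0&S&*\\0&0&1\end{pmatrix}=S\ltimes N,\qquad S=\SL_r(\R),
\]
where $N$ is the unipotent radical. For $m=1$ these groups appear in \cite{S3}. The group $Q$ is perfect and contains $\tau(M_{m,n})$, and $\Gamma=Q\cap\SL_k(\Z)$ is a lattice in it. We identify $X=Q/\Gamma$ with the set of lattices $Q\Z^k$, and write $\vol$ for its invariant probability measure. Call a sequence of positive diagonal matrices $g_i\in S$ \emph{expanding} if its entries indexed by $I$ tend to $\infty$ and those indexed by $J$ tend to $0$.

\begin{thm}\label{thm:equi}
If $F$ is regular and $(g_i)$ is expanding, then for all $f\in C_c(X)$,
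\[
\int f\big(g_i\tau(F(s))\Gamma\big)\,d\nu(s)\longrightarrow\int_Xf\,d\vol.
\]
\end{thm}

\begin{cor}\label{cor:dense}
If $\mu$ is admissible and $(g_i)$ is expanding, then for $\mu$-a.e.\ $Y$ every point of $X$ is a limit point of the sequence $g_i\tau(Y)\Gamma$.
\end{cor}

\begin{proof}
Fix $i_0$ and a nonempty open $O\subset X$. Consider the set of $\eta\in\pi^{-1}\mathcal O$ such that $g_i\tau(F(\pi\eta))\Gamma\notin O$ for all $i\ge i_0$. By Theorem \ref{thm:equi}, its relative measure is at most $1-\vol(O)$ in each cylinder $[w]$ for which $F\circ\phi_w$ is regular. By Lemma \ref{lem:regular} and the density theorem for cylinders, it is null. Now let $O$ run through a countable base.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Any sequence $\vt_i\in\TT$ with $\|\vt_i\|\to\infty$ has a subsequence along which each coordinate converges or tends to $\infty$. Let $I$ and $J$ collect the coordinates of the second kind; both are nonempty. Then
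\begin{equation}\label{eq:split}
g_{\vt_i}=b_ig_i,\qquad (g_i)\text{ expanding},\qquad b_i\to b\in\SL_k(\R).
\end{equation}
Let $\vre<\vre'<\vre(\TT)$. By \eqref{eq:threshold} we can choose such a sequence, and matrices $Y^{(i)}$, with $\delta(g_{\vt_i}\tau(Y^{(i)})\Z^k)>\vre'$. So the open set $\{x\in X:\delta(bx)>\vre\}$ is nonempty. By Corollary \ref{cor:dense}, $\mu$-a.e.\ $Y$ satisfies $\delta(g_{\vt_i}\tau(Y)\Z^k)>\vre$ for infinitely many $i$.
\end{proof}

\section{Limit measures and quantitative nondivergence}\label{s:limits}

Fix a regular $F$ and an expanding sequence $(g_i)$. Let $\theta_{i,w}$ be the image of $\nu$ under $s\mapsto g_i\tau(F(\phi_ws))\Gamma$. Take all weak-$*$ limit points of the sequences $(\theta_{i,w})_i$, each with $w$ fixed, and let $\mathcal M$ be the closure of the resulting set. A bar denotes projection from $Q$ to $S$, or from $X$ to $\bar X=S/\SL_r(\Z)$. The latter map is proper.

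\subsection{Expansion of vectors}
Call a complex algebraic representation $V$ of $Q$ \emph{special} if it has no nonzero fixed vector and, in some basis, the matrix entries of $\tau(Y)$ belong to $\mathcal E$. An example is $\bigoplus_{0<j<r}\bigwedge^j\C^r$, on which $Q$ acts through $S$. We give $V$ a Hermitian norm. By (R1), the functions $s\mapsto\|h\tau(F(s))\vv\|$ are good, uniformly in $\vv\in V$ and $h\in\operatorname{End}V$.

\begin{lem}\label{lem:expand}
For special $V$ and any word $w$, there are $M_i\to\infty$ such that $\|g_i\tau(F(\cdot))\vv\|_w\ge M_i\|\vv\|$ for all $\vv\in V$.
\end{lem}

\begin{proof}
The map $f\mapsto\|f\circ F\|_w$ is a norm on $\mathcal E$, so it suffices to bound $\sup_{\|Y\|\le2}\|g_i\tau(Y)\vv\|$ from below. Let $\mathrm{pr}$ be the $S$-equivariant projection of $V$ onto the sum of its nontrivial irreducible $S$-submodules. By \cite[Proposition 2.4]{KW}, in a representation of $S$ with no nonzero fixed vector one has $\sup_{Y'}\|g_i\tau(Y')\vv'\|\ge M_i'\|\vv'\|$ for all $\vv'$. Here $M_i'\to\infty$, and $Y'$ ranges over the matrices of norm at most $1$ supported on $I\times J$. As $\tau(Y'+Y)=\tau(Y')\tau(Y)$, we get
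\[
\sup_{\|Y\|\le2}\|g_i\tau(Y)\vv\|\gg M_i'\sup_{\|Y\|\le1}\|\mathrm{pr}\,\tau(Y)\vv\|.
\]
If the last supremum vanishes, then $\vv$ is fixed by $\tau(-Y)S\tau(Y)$ for all small $Y$. So $\vv$ is killed by $\mathfrak{sl}_r$ and by its brackets with $\Lie\tau(M_{m,n})$. These generate $\Lie Q$, so $\vv=0$. Thus the last supremum is a norm on $V$.
\end{proof}

\subsection{Uniform tightness}
We use quantitative nondivergence \cite{KM} in its form for Besicovitch metric spaces \cite[Theorem 2.2]{K}. For the ultrametric space $\Sigma^\N$ with the doubling measure $\PP$ it reads as follows. Let $H:\K\to S$ be continuous. Suppose that for each nonzero decomposable $\vv\in\bigwedge^j\Z^r$, $0<j<r$, the function $\|H(\cdot)\vv\|$ is $(C,\alpha)$-good and has maximum at least $1$. Then $\nu\{s:\delta(H(s)\Z^r)<\epsilon\}\le C_1\epsilon^\alpha$ for all $\epsilon>0$, with $C_1$ independent of $H$.

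\begin{prop}\label{prop:tight}
Every $\theta\in\mathcal M$ is a probability measure, and the family $\{h\bar\theta:h\in S\}$ is tight.
\end{prop}

\begin{proof}
Fix $h$ and $w$. By Lemma \ref{lem:expand}, the statement above applies to $H=hg_i\overline{\tau(F\circ\phi_w)}$ for all large $i$. So $h\bar\theta_{i,w}\{\delta<\epsilon\}\le C_1\epsilon^\alpha$ for these $i$ and all $\epsilon$, with $C_1$ and $\alpha$ independent of $h$ and $w$. By Mahler's criterion no mass is lost in limits, and the inequality passes to $\mathcal M$.
\end{proof}

\subsection{Linearization}
Let $V$ be special, and let $\vv_1,\dots,\vv_l\in V$ be nonzero. Call $\mathcal D=\Gamma(\vv_1\otimes\dots\otimes\vv_l)\subset V^{\otimes l}$ a \emph{test orbit} if it meets each bounded set in finitely many points. For $u\in Q$, let $u_j$ denote $u$ acting on the $j$th factor alone. Say that a tensor is \emph{$u$-fixed} if it is fixed by every $u_j$.

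\begin{lem}\label{lem:linear}
Let $\theta\in\mathcal M$ and $u\in Q$, and let $\mathcal D$ be a test orbit. For $\theta$-a.e.\ $g\Gamma$, the set of $u$-fixed tensors in $g\mathcal D$ is empty or infinite.
\end{lem}

\begin{proof}
For $M,M'\in\N$ and $0<\epsilon<1$, put
\[
\Psi(\vv)=\max\Big(\|\vv\|/M,\ M'\max_j\|u_j\vv-\vv\|\Big).
\]
Let $O_{M,M'}$ be the set of $g\Gamma$ for which $\Psi(g\mathcal D)$ meets $[0,\epsilon)$ and misses $[\epsilon,1]$. It is open. We claim that $\theta(O_{M,M'})\ll\epsilon^{\alpha'}$ for some $\alpha'>0$, uniformly in $M$ and $M'$.

The functions $f_\vv(s)=\Psi(g_i\tau(F(\phi_ws))\vv)$, $\vv\in\mathcal D$, are maxima of products of good functions. So they are $(C',\alpha')$-good, uniformly in $i,w,\vv,M,M'$. Call a word $v$ \emph{marked} if $\|f_\vv\|_v\le1$ for some $\vv\in\mathcal D$. By Lemma \ref{lem:expand} and \eqref{eq:good}, the empty word is not marked once $i$ is large in terms of $w$ and $M$. Let $E$ be the set of $\eta$ with $g_i\tau(F(\phi_w\pi\eta))\Gamma\in O_{M,M'}$. By continuity each $\eta\in E$ has a marked prefix. So $E$ is covered by the disjoint cylinders $[v]$, where $v$ is marked and no proper prefix of $v$ is. For such $v$ and a corresponding $\vv$, \eqref{eq:good} gives $\|f_\vv\|_v\gg1$. On $E\cap[v]$ we have $f_\vv\circ\pi\le1$, and hence $f_\vv\circ\pi<\epsilon$. So $\PP(E\cap[v])\ll\epsilon^{\alpha'}p_v$. Summing over $v$ and passing to limits proves the claim.

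Suppose that the set of $u$-fixed tensors in $g\mathcal D$ is finite and nonempty. If $M$ is large, they all have $\Psi<\epsilon$. If then $M'$ is large, all other elements of $g\mathcal D$ have $\Psi>1$. So $g\Gamma\in\liminf_M\liminf_{M'}O_{M,M'}$. By Fatou's lemma this set has measure $O(\epsilon^{\alpha'})$, and $\epsilon$ is arbitrary.
\end{proof}

\subsection{Subgroups containing a transvection}
A \emph{transvection} is a unipotent matrix $u$ such that $u-1$ has rank one. We need a classical fact: an irreducible Lie subalgebra of $\mathfrak{sl}_r(\C)$ which contains a nilpotent of rank one is either $\mathfrak{sl}_r(\C)$ or the symplectic algebra of a nondegenerate alternating form. See \cite{Mc} and \cite[Chapter 1]{Ka}.

\begin{prop}\label{prop:generic}
Let $\theta\in\mathcal M$ and let $u\in S$ be a transvection. For $\theta$-a.e.\ $g\Gamma$, the element $g^{-1}ug$ lies in no proper algebraic $\Q$-subgroup of $Q$.
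\end{prop}

\begin{proof}
Let $W$ be the smallest $\Q$-subgroup containing $g^{-1}ug$. It is connected, and $\bar W$ is the smallest $\Q$-subgroup of $S$ containing $u'=\bar g^{-1}u\bar g$. We discard null sets in four steps, using countably many test orbits in all.

\emph{Step 1: $u'$ preserves no proper nonzero rational subspace.} A $u$-invariant subspace either contains the line $\operatorname{im}(u-1)$ or lies in the hyperplane $\ker(u-1)$. Let $h_t\in S$ act as $e^{-(r-1)t}$ on this line and as $e^t$ on a complement. Let $h_t'\in S$ act as $e^{-t}$ on the hyperplane. Suppose that a proper nonzero $u$-invariant subspace is spanned by vectors of $x=\bar g\Z^r$. Its covolume tends to $0$ under $h_t$ or under $h'_t$, so $\delta(h_tx)\to0$ or $\delta(h_t'x)\to0$. By Proposition \ref{prop:tight}, this happens on a null set.

\emph{Step 2: $\bar W$ is irreducible over $\C$.} By Step 1, the commutant $\mathbb F$ of $u'$ in $M_{r,r}(\Q)$ is a division algebra. Its action on the line $\operatorname{im}(u'-1)$ embeds it in $\R$, so it is a number field. Suppose that it contains a nonscalar integer matrix $\beta$. Then $\beta$ is diagonalizable over $\C$. Let $\vv_1,\dots,\vv_l$, $l\ge2$, span the top exterior powers of its eigenspaces, and put $\vv=\vv_1\otimes\dots\otimes\vv_l$.

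The rule $\gamma\vv\leftrightarrow\gamma\beta\gamma^{-1}$, $\gamma\in\SL_r(\Z)$, is a bijection, because an element commuting with $\beta$ multiplies $\vv$ by its determinant. Also $\gamma\vv_1\wedge\dots\wedge\gamma\vv_l$ does not depend on $\gamma$. So if $\|\gamma\vv\|$ is bounded, then a matrix formed from orthonormal bases of the eigenspaces of $\gamma\beta\gamma^{-1}$ has determinant bounded away from $0$, and the integer matrix $\gamma\beta\gamma^{-1}$ is bounded. Thus $\Gamma\vv$ is a test orbit. The $u$-fixed tensors in $g\Gamma\vv$ correspond to the conjugates of $\beta$ that lie in $\mathbb F$. These are roots of one polynomial in a field, so they form a finite nonempty set. By Lemma \ref{lem:linear}, $\mathbb F=\Q$ almost surely. Together with Step 1 and Wedderburn's theorem, this gives irreducibility over $\C$.

\emph{Step 3: $\bar W=S$.} Otherwise $\bar W$ is symplectic and $r\ge4$. Its fixed vectors in $\bigwedge^2\C^r$ form a rational line; let $\vv$ be a primitive integer vector on it. A rational vector fixed by $u'$ is fixed by $\bar W$. So the $u$-fixed vectors in $g\Gamma\vv$ are $g\vv$ and possibly $-g\vv$, and Lemma \ref{lem:linear} applies.

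\emph{Step 4: $W=Q$.} Otherwise the image of $\Lie(W\cap N)$ in $N/[N,N]$ is a proper rational $S$-submodule. Now $N/[N,N]$ is a sum of copies of $\R^r$ and its dual. So this submodule is killed by a rational $S$-equivariant surjection onto $V_0$, where $V_0$ is $\R^r$ or its dual. We get a surjection $Q\to S\ltimes V_0$, and so a representation of $Q$ on $V_0\oplus\R$. It has no nonzero fixed vector, and the entries of $\tau(Y)$ in it are affine in $Y$, so its complexification is special. The image of $W$ has Lie algebra isomorphic to $\mathfrak{sl}_r$. By complete reducibility it fixes a rational vector $\vv\notin V_0$. The test orbit $\Gamma\vv$ lies in $\vv+V_0$, and by Step 1 no nonzero rational vector of $V_0$ is fixed by $u'$. So $g\vv$ is the only $u$-fixed vector in $g\Gamma\vv$, and Lemma \ref{lem:linear} applies again.
\end{proof}

\section{Theorem \ref{thm:equi} and measure rigidity}\label{s:rigid}

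\subsection{Stationary measures}\label{ss:stationary}
For the sake of an induction, in \S\S\ref{ss:stationary}--\ref{ss:rigidproof} we let $Q=S\ltimes N$ be any perfect linear $\Q$-group with $S=\SL_r(\R)$ and $N$ unipotent. We let $\Gamma$ be an arithmetic lattice projecting onto $\SL_r(\Z)$, and put $X=Q/\Gamma$. Fix an orthogonal decomposition $\R^r=E_1\oplus E_2\oplus E_3$ with $E_1,E_3\ne0$. Put $\mathfrak u=\Hom(E_3,E_1)\subset\mathfrak{sl}_r$ and $U=\exp\mathfrak u$, and let $Z$ be the centralizer of $U$ in $Q$. Fix a linear surjection $A_0:\R^d\to\mathfrak u$, and let
\[
\mathcal A=\{A_0L:L\text{ a linear similarity of }\R^d\},\qquad\Omega=\Sigma^{-\N}\times\mathcal A\times X.
\]
For $z=(\omega,A,x)\in\Omega$, let $\|z\|$ be the Euclidean operator norm of $A$. Let $\nu_z$ be the image of $\nu$ under $s\mapsto\exp(As)x$. Words act on the right by
\[
zw=\big(\omega w,\ AL_w,\ \exp(A\phi_w(0))x\big),
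\]
so that $\|zw\|=\rho_w\|z\|$ and $\nu_z=\sum_ap_a\nu_{za}$. The group $Z$ acts on the last coordinate, and this commutes with the action of words.

For each $j\ge0$ there is a unique way to write $z=z^{(j)}v$ with $|v|=j$. We call the $z^{(j)}$ the \emph{ancestors} of $z$, and $z$ their \emph{descendant}. The last two coordinates of $z^{(j)}w$ are
\begin{equation}\label{eq:cousin}
AL_v^{-1}L_w\qquad\text{and}\qquad\exp\big(A\phi_v^{-1}\phi_w(0)\big)x.
\end{equation}
Put $\Omega_R=\{z:\|z\|\le R<\|z^{(1)}\|\}$. Every $z$ with $\|z\|\le R$ has exactly one ancestor $z_R$ in $\Omega_R$.

A Radon measure $\sigma$ on $\Omega$ is \emph{stationary} if $\sigma(Ea)=p_a\sigma(E)$ for all Borel $E$ and all $a\in\Sigma$. In that case, for $R\le R'$ and $f\geq0$,
\begin{equation}\label{eq:sections}
\int_{\Omega_R}f\,d\sigma=\int_{\Omega_{R'}}\ \sum_{w:\,zw\in\Omega_R}p_wf(zw)\,d\sigma(z).
\end{equation}
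So the measure $\theta_\sigma=\int_{\Omega_R}\nu_z\,d\sigma(z)$ does not depend on $R$.

\begin{thm}\label{thm:rigid}
Let $\sigma$ be stationary, with $\theta=\theta_\sigma$ a probability measure. Suppose that
\begin{itemize}
\item[(i)] the family $\{h\bar\theta:h\in S\}$ is tight;
\item[(ii)] for $\theta$-a.e.\ $g\Gamma$, the group $g^{-1}Ug$ lies in no proper $\Q$-subgroup of $Q$.
\end{itemize}
Then $\theta=\vol$.
\end{thm}

On the probability space $(\Omega_1,\sigma)$, the $\sigma$-algebras $\mathcal B_R$ generated by $z_R$ decrease to a tail algebra $\mathcal B_\infty$. By \eqref{eq:sections},
\begin{equation}\label{eq:cond}
\mathbb E(f\mid\mathcal B_R)(z)=\sum_{w:\,z_Rw\in\Omega_1}p_wf(z_Rw).
\end{equation}
In particular $\mathbb E(\nu_z\mid\mathcal B_R)=\nu_{z_R}$. As $R$ grows, $z_R$ runs through all the ancestors of $z$. By reverse martingale convergence, the probability measure
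\[
e(z)=\lim_{j\to\infty}\nu_{z^{(j)}}
\]
exists for a.e.\ $z\in\Omega_1$ and equals $\mathbb E(\nu_z\mid\mathcal B_\infty)$. Wherever $e(z)$ exists,
\begin{equation}\label{eq:equivariant}
e(zw)=e(z^{(j)})=e(z),\qquad e(cz)=c\,e(z)\quad(c\in Z).
\end{equation}
So $e$ is defined almost everywhere on $\Omega$. If we restrict $\sigma$ to a set of positive measure defined by a condition on $e(z)$, and normalize, then the hypotheses of Theorem \ref{thm:rigid} are preserved.

\subsection{Unipotent invariance}

\begin{prop}\label{prop:unipotent}
For $\sigma$-a.e.\ $z$, the measure $e(z)$ is invariant under a nontrivial one-parameter unipotent subgroup of $Z$.
\end{prop}

\begin{proof}
Suppose not. After restricting $\sigma$, we may assume that the conclusion fails almost everywhere.

\emph{Step 1: a Lusin set.} The set $\Omega^*=\{\rho/2\le\|z\|\le2\}$ contains $\Omega_1$. It has finite measure, being covered by finitely many $\Omega_R$. Choose a compact $\mathcal C\subset\Omega^*$ of nearly full measure, such that $e$ is defined and continuous on $\mathcal C$ and the conclusion fails at each point of $\mathcal C$. Put
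\[
\psi(z)=\sum_{w:\,zw\in\Omega^*\smallsetminus\mathcal C}p_w.
\]
Then $(\psi(z_R))_{R\ge2}$ is a reverse martingale with mean $\sigma(\Omega^*\smallsetminus\mathcal C)$. By Doob's inequality, there is a set $\mathcal C'\subset\mathcal C\cap\Omega_1$ of positive measure such that $\psi\le1/4$ at every ancestor of norm greater than $2$ of every point of $\mathcal C'$.

\emph{Step 2: nearby points do not drift apart.} We claim that there is $\kappa>0$ with the following property. Let $z=(\omega,A,x)$ and $z'=(\omega',A',qx)$ lie in $\mathcal C'$, with $q\in Q$, $\|A-A'\|<\kappa$ and $\|q-1\|<\kappa$. If $\omega$ and $\omega'$ both end with the word $v$, then
\begin{equation}\label{eq:nodrift}
\|\exp(A's)\,q\exp(-As)-1\|\le1\qquad\text{for all }s\in\phi_v^{-1}B.
\end{equation}

Otherwise take a sequence of counterexamples with $\kappa\to0$, each with $v$ as short as possible. We omit the index of the sequence. Necessarily $j=|v|\to\infty$. So we may assume that $z$ and $z'$ converge to the same point $z_\infty\in\mathcal C$. Consider the polynomial maps
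\[
P(s)=\exp(A'\phi_v^{-1}s)\,q\exp(-A\phi_v^{-1}s),
\]
which have bounded degree. By minimality, $\|P-1\|\le1$ on $\phi_aB$, where $a$ is the first letter of $v$. So we may assume that $P$ converges to a polynomial map $P_\infty:\R^d\to Q$. Since $P(\phi_v0)=q\to1$ and $\sup_B\|P-1\|>1$, the map $P_\infty$ takes the value $1$ and is not constant. Letting $L_v\to0$ in
\[
P(s+L_vs')=\exp(A's')P(s)\exp(-As')
\]
shows that $P_\infty$ takes values in $Z$.

By Step 1, for a set of $\eta\in\Sigma^\N$ of measure at least $1/2$, no prefix $w$ of $\eta$ puts $z^{(j)}w$ or $z'^{(j)}w$ in $\Omega^*\smallsetminus\mathcal C$. So a set of $\eta$ of measure at least $1/2$ has this property for infinitely many terms of our sequence. Fix such an $\eta$, pass to those terms, and let $w$ be the prefix with $z^{(j)}w\in\Omega_1$. Then $|w|\to\infty$. Since $\|A'\|/\|A\|\to1$, both $z^{(j)}w$ and $z'^{(j)}w$ eventually lie in $\Omega^*$, hence in $\mathcal C$. Along a subsequence $z^{(j)}w\to z^*\in\mathcal C$. The maps $L_v^{-1}L_w$ are bounded, so \eqref{eq:cousin} gives $z'^{(j)}w\to P_\infty(\pi\eta)z^*$. By \eqref{eq:equivariant} and the continuity of $e$ on $\mathcal C$,
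\[
e(z^*)=e(z_\infty)=e\big(P_\infty(\pi\eta)z^*\big)=P_\infty(\pi\eta)\,e(z^*).
\]
So $P_\infty(s)$ lies in the closed group $H=\{c\in Z:c\,e(z_\infty)=e(z_\infty)\}$ for a set of $s$ of positive $\nu$-measure. By Lemma \ref{lem:null}, applied in a chart, and analytic continuation, the analytic map $s\mapsto P_\infty(s)H\in Q/H$ is constant. Hence $P_\infty(\R^d)\subset H$.

Let $\gamma(t)$ be a nonconstant restriction of $P_\infty$ to a line. Since $\det\gamma=1$, each $G_l=\gamma^{(l)}\gamma^{-1}$ is a polynomial, and $G_1\ne0$ takes values in $\Lie H$. Let $\xi t^\ell$ be the leading term of $G_1$. From $G_{l+1}=G_l'+G_lG_1$ we see that $G_l=\xi^lt^{l\ell}+{}$lower terms. But $G_l=0$ for large $l$. So $\xi$ is a nonzero nilpotent in $\Lie H$, contrary to $z_\infty\in\mathcal C$. This proves the claim.

\emph{Step 3: absence of drift contradicts tightness.} We may take $\kappa$ as small as we like. Choose $\mathcal C''\subset\mathcal C'$ of measure $2\beta>0$, any two points of which satisfy the two $\kappa$-closeness conditions of Step 2. Let $R$ be large; implied constants will not depend on $R$ or $z$. By \eqref{eq:sections}, the points $z\in\Omega_{R^2}$ with $\sum_{w:\,zw\in\mathcal C''}p_w\ge\beta$ form a set of measure at least $\beta$. Fix such a $z=(\omega,A,x)$.

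Each descendant of $z$ in $\Omega_1$ is uniquely of the form $zwv$ with $zw\in\Omega_R$, and then $\rho/R<\rho_v<1/(\rho R)$. An infinite sequence has $O(1)$ prefixes $v$ in this range, so the sum of $p_v$ over the range is $O(1)$. Hence there is one such $v$ for which
\[
\mathcal W=\{w:zw\in\Omega_R,\ zwv\in\mathcal C''\}\qquad\text{satisfies}\qquad\sum_{w\in\mathcal W}p_w\gg1.
\]
For $w\in\mathcal W$ put $s_w=\phi_{wv}(0)$ and $A_w=AL_{wv}$. Fix $w_0\in\mathcal W$. Then $\exp(As_w)x=q_w\exp(As_{w_0})x$ with $\|q_w-1\|<\kappa$. So the elements
\[
\gamma_w=\exp(-As_w)\,\bar q_w\exp(As_{w_0})\in S
\]
fix $\bar x$. We show that many of them are distinct, and that a single conjugation makes them all bounded.

If $\gamma_w=\gamma_{w'}$, then $\exp(A(s_w-s_{w'}))=\bar q_w\bar q_{w'}^{-1}$ is bounded. Since $\|AL_w\|\le R$, it follows that $\phi_w\K\subset\{s:\|A(s-s_{w'})\|\le3R\}$. As $\|A\|\gg R^2$ and affine functions are good by Lemma \ref{lem:good}, this set has $\nu$-measure $O(R^{-\alpha})$. The cylinders $[w]$, $w\in\mathcal W$, are disjoint. So there are $\gg R^\alpha$ distinct $\gamma_w$.

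Next, $\phi_v^{-1}B$ is a ball of radius comparable to $R$ which contains $0$. By \eqref{eq:nodrift}, the polynomial $(1+A_ws)\bar q_w(1-A_{w_0}s)$ is therefore $O(1)$ for $\|s\|\le R$. Separating its linear and quadratic parts gives, for $\|s\|\le1$,
\[
(A_ws)\bar q_w-\bar q_w(A_{w_0}s)=O(R^{-1}),\qquad(A_ws)\bar q_w(A_{w_0}s)=O(R^{-2}).
\]
Let $q_{ij}:E_j\to E_i$ be the blocks of $\bar q_w$. Then $(A_ws)q_{32}$ and $q_{21}(A_{w_0}s)$ are $O(R^{-1})$, and $(A_ws)q_{31}(A_{w_0}s)$ is $O(R^{-2})$. The linear maps sending $q_{32},q_{21},q_{31}$ to these polynomials in $s$ are injective when $A_w=A_{w_0}$; for the last one, choose $s$ so that $A_{w_0}s$ is the transpose of $q_{31}$. By compactness they are uniformly injective when $\kappa$ is small. Hence
\[
q_{21},\,q_{32}=O(R^{-1}),\qquad q_{31}=O(R^{-2}).
\]
Let $h_R\in S$ be proportional to the map acting as $R^{-1},1,R$ on $E_1,E_2,E_3$. Conjugation by $h_R$ multiplies $q_{ij}$ by $R^{i-j}$. So $h_R\bar q_wh_R^{-1}$ is bounded, and so is $h_R\exp(As)h_R^{-1}=\exp(R^{-2}As)$ for $s\in B$.

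Thus the stabilizer of $h_R\bar x$ has $\gg R^\alpha$ elements in a fixed compact subset of $S$. The number of such elements is bounded on compact subsets of $\bar X$. Also $h_R\bar\nu_z$ is supported within bounded distance of $h_R\bar x$. So for any compact subset of $\bar X$ and all large $R$, the measure $h_R\bar\theta$ gives mass at least $\beta$ to its complement. This contradicts (i).
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}\label{ss:rigidproof}
For a nilpotent $\xi\in\Lie Q$ and $g\in Q$, let $W(\xi,g)$ be the smallest $\Q$-subgroup containing $g^{-1}\exp(\R\xi)g$. We use Ratner's equidistribution theorem \cite{R2} in its arithmetic form (see \cite[\S3]{S1}). It says that the trajectory $\exp(t\xi)g\Gamma$ is uniformly distributed for the $gW^\circ g^{-1}$-invariant probability measure on $gW^\circ\Gamma$, where $W^\circ$ is the identity component of the real points of $W(\xi,g)$.

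By Proposition \ref{prop:unipotent} and measurable selection, choose a nonzero nilpotent $\xi(z)\in\Lie Z$, depending only on $e(z)$, whose flow preserves $e(z)$. We first show that $W=W(\xi(z),g)$ is normal in $Q$ for a.e.\ $z=(\omega,A,g\Gamma)\in\Omega_1$.

Let $\vv_W$ span $\bigwedge^{\dim W}\Lie W$, and be primitive with respect to a fixed $\Gamma$-invariant rational lattice in $\Lie Q$. The number $f(z)=\|g\vv_W\|$ does not depend on the choice of $g$. Since $U$ commutes with $\xi(z)$, \eqref{eq:cousin} gives
\[
f(z^{(j)}w)=\|\Phi(\phi_v^{-1}\phi_w0)\|,\qquad\text{where }\Phi(s)=\exp(As)g\vv_W,\quad z=z^{(j)}v.
\]
By martingale convergence, for a.e.\ $z$ there is $M$ such that $\mathbb E(1_{f\le M}\mid\mathcal B_R)(z)\ge1/2$ for all large $R$. The measures $\sum_wp_w\delta_{\phi_w0}$, with $w$ as in \eqref{eq:cond}, converge to $\nu$. If the polynomial $\Phi$ were nonconstant, then $\sup_B\|\Phi\circ\phi_v^{-1}\|$ would tend to $\infty$ with $j$. A limit of the normalized maps $\Phi\circ\phi_v^{-1}$ would then be a nonzero polynomial vanishing on a set of $\nu$-measure at least $1/2$, contrary to Lemma \ref{lem:null}. So $g^{-1}Ug$ fixes the rational vector $\vv_W$. The property in (ii) is constant along $U$-orbits, so it holds at $g\Gamma$ for a.e.\ $z$. Hence $Q$ fixes $\vv_W$, and $W$ is normal.

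Normality of $W(\xi(z),\cdot)$ is also constant along $U$-orbits, so it holds $\nu_z$-almost everywhere. As $\xi(z)$ is $\mathcal B_\infty$-measurable, conditioning shows that it holds $e(z)$-almost everywhere, for a.e.\ $z$. When $W(\xi(z),g)$ is normal, it equals the smallest normal $\Q$-subgroup $W_z$ containing $\exp(\R\xi(z))$. This group is nontrivial and connected. Since $Q$ is perfect, either $W_z=Q$ or $W_z\subset N$. Integrating Ratner's theorem against $e(z)$, we find that $e(z)$ is $W_z$-invariant.

There are countably many possibilities for $W_z$. Splitting $\sigma$ accordingly, we may assume that $W_z=W$ is constant. Then $\theta=\int_{\Omega_1}e(z)\,d\sigma$ is $W$-invariant. If $W=Q$ we are done. Otherwise, project the last coordinate of $\Omega$ to $Q/W\Gamma$. The image of $\sigma$ satisfies the hypotheses for the group $Q/W$. By induction on $\dim Q$, the image of $\theta$ is the invariant measure. The fibers are compact $W$-orbits and $\theta$ is $W$-invariant, so $\theta=\vol$. \qed

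\subsection{Proof of Theorem \ref{thm:equi}}
Return to the setting of \S\ref{s:limits}, and suppose that the theorem fails. After passing to a subsequence, $\theta_w=\lim_i\theta_{i,w}$ exists for all $w$, and $\theta_\varnothing(f_0)>\vol(f_0)$ for some $f_0\in C_c(X)$. Since $\theta_w=\sum_ap_a\theta_{wa}$, there is $\eta\in\Sigma^\N$ such that $\theta_w(f_0)\ge\theta_\varnothing(f_0)$ for all its prefixes $w$. Let $\theta$ be a limit point of these $\theta_w$, and put $s_0=\pi\eta$. Then $\theta\in\mathcal M$ and $\theta\ne\vol$.

Identify $M_{m,n}$ with $\Lie\tau(M_{m,n})$. Conjugation by $g_i$ multiplies each entry by a positive factor; let $\Lambda_i\to\infty$ be the largest one. Along a subsequence, $\Lambda_i^{-1}\Ad(g_i)$ converges on $M_{m,n}$ to a map $\Pi(Y)=D_1YD_2$, where $D_1,D_2$ are nonzero diagonal matrices supported on $I$ and $J$. By (R3), the image of $A_0=\Pi\circ DF(s_0)$ is $\mathfrak u=\Hom(E_3,E_1)$ for some nonzero $E_1\subset\R^I$ and $E_3\subset\R^J$. So we are in the setting of \S\ref{ss:stationary}.

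Passing to a further subsequence, choose prefixes $w_i$ of $\eta$ with
\[
\theta_{i,w_i}\to\theta,\qquad\rho_{w_i}\to0,\qquad\Lambda_i\rho_{w_i}\to\infty.
\]
Fix $\omega_0\in\Sigma^{-\N}$. For each finite word $w$ put
\[
z_i(w)=\big(\omega_0w,\ \Lambda_iA_0L_{w_iw},\ g_i\tau(F(\phi_{w_iw}0))\Gamma\big),
\]
and let $\sigma_i=\sum_wp_w\delta_{z_i(w)}$. For each $R$ we have $\sigma_i(\Omega_R)=1$ when $i$ is large. So we may assume that $\sigma_i$ converges vaguely to a Radon measure $\sigma$.

Write $z_i(w)=(\omega,A,x)$. Since $F$ is $C^1$ and $\phi_{w_i}B$ shrinks to $s_0$,
\begin{equation}\label{eq:tangent}
g_i\tau(F(\phi_{w_iw}s))\Gamma=\exp(As+o(1))x\qquad(i\to\infty),
\end{equation}
uniformly for $s\in B$ and $\|A\|$ bounded. In particular, $z_i(wa)$ and $z_i(w)a$ differ only in the last coordinate, by an element tending to $1$. Therefore $\int f\,d\sigma=\sum_ap_a\int f(za)\,d\sigma(z)$ for $f\in C_c(\Omega)$; that is, $\sigma$ is stationary.

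Choose $R$ so that the boundary of $\Omega_R$ is $\sigma$-null; this excludes only countably many values. For $f\in C_c(X)$, the function $z\mapsto\nu_z(f)$ is continuous, with compact support in the closure of $\Omega_R$. By \eqref{eq:tangent},
\[
\theta_\sigma(f)=\lim_i\int_{\Omega_R}\nu_z(f)\,d\sigma_i(z)=\lim_i\theta_{i,w_i}(f)=\theta(f).
\]
Hypothesis (i) of Theorem \ref{thm:rigid} holds by Proposition \ref{prop:tight}. Since $U$ contains a transvection, (ii) holds by Proposition \ref{prop:generic}. So $\theta=\vol$, a contradiction. \qed

\section{Examples and applications}\label{s:examples}

\subsection{The constants in Theorem \ref{thm:constants}}\label{ss:constants}
By Theorem \ref{thm:main}, we need lower bounds for $\vre(\TT)$. Take any sequence in $\TT$ as in \eqref{eq:split}. Corollary \ref{cor:dense} and \eqref{eq:threshold} give
\[
\vre(\TT)\ge\delta(bx)\qquad\text{for all }x\in X.
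\]
If $\TT$ drifts away from walls, we can arrange $r=k$ and $b=1$. Taking $x=\Z^k$ proves (a).

For (b), put $\vre=2^{2/k-1}$. We need a lattice in $X$ with no nonzero point in the box $b^{-1}(-\vre,\vre)^k$. For a row outside $I$ the half-side of this box is at most $1$. Enlarge it, by a factor at most $2$, to the reciprocal of an integer. For a column outside $J$ the half-side is at least $1/2$. Enlarge it, by a factor at most $2$, to an integer. Call the new half-sides $1/M_1,1/M_2,\dots$ and $N_1,N_2,\dots$ respectively. At most $k-2$ sides were changed, so the product of all half-sides is at most $2^{k-2}\vre^k=1$. Apply a diagonal element of $S$, which preserves $X$, and enlarge further. We may then assume that the half-sides indexed by $I\cup J$ equal $1$, with two exceptions: $1/\prod N_l$ in one row $i_0\in I$, and $\prod M_l$ in one column $j_0\in J$.

Let row $i_0$ of $Y$ have the entries $1/N_1,1/(N_1N_2),\dots$ in the columns outside $J$. Let column $j_0$ have the entries $1/M_1,1/(M_1M_2),\dots$ in the rows outside $I$. Let all other entries vanish, and suppose that $(Y\vq-\vp,\vq)$ lies in the box. Row $i_0$ forces $\sum_lq_l/(N_1\cdots N_l)$, taken over the columns outside $J$, to be an integer. As $|q_l|<N_l$, these $q_l$ vanish, starting from the last. The rows outside $I$ force, in turn, $M_1$, $M_1M_2,\dots$ to divide $q_{j_0}$, so $q_{j_0}=0$. The remaining coordinates of $\vq$, and then those of $\vp$, are integers of absolute value less than $1$. This proves (b).

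The constant $1$ is optimal by Dirichlet's theorem. For the constant in (b) we extend the example of \cite[\S4.4]{KW}. Let $2^{2/k-1}<\vre<1$, and let $\lambda>1$ be close to $1$. Let $\TT$ be the unbounded set of $\vt\in\fa^+$ with
\[
\vre e^{-t_i}=\lambda/2\quad(2\le i\le m),\qquad\vre e^{t_{m+j}}=\lambda\quad(1\le j<n).
\]
The inequalities in \eqref{eq:system} for the rows $i\ge2$ can be satisfied for any $\vq$. For integers, the others are equivalent to
\[
|Y_1\vq-p_1|<\vre e^{-t_1},\qquad|q_j|<2\quad(j<n),\qquad|q_n|<\vre e^{t_k}.
\]
The product of these bounds is $\vre^k(2/\lambda)^{k-2}>1$. By Minkowski's theorem, $\DI_\vre(\TT)=M_{m,n}$. This completes the proof of Theorem \ref{thm:constants}. \qed

\subsection{One linear form}\label{ss:oneform}
Let $m=1$ and $N_j=\lceil\vre e^{t_{1+j}}\rceil$. The bounds on $\vq$ in \eqref{eq:system} say that $|q_j|<N_j$. If $\vre e^{-t_1}\prod N_j>1$, the system is solvable for every $Y$ by Minkowski's theorem. Otherwise, as above, it is not solvable for $Y=(1/N_1,1/(N_1N_2),\dots)$. Hence
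\[
\vre(\TT)=\inf\Big\{\vre:\ \vre\prod_{j=1}^n\frac{\lceil\vre e^{t_{1+j}}\rceil}{e^{t_{1+j}}}>1\ \text{ for all $\vt\in\TT$ of large norm}\Big\}.
\]
When all $e^{t_{1+j}}$ are integers, as in \cite{S3,SY}, this equals $1$.

\subsection{General friendly measures}\label{ss:friendly}
Let $m=n=1$ and $\TT=\fa^+$, so that $\vre(\TT)=1$. Let $\mu$ be the natural Hausdorff measure on the set of numbers in $[0,1]$ whose partial quotients are $1$ or $2$. It is Ahlfors regular, so it satisfies the hypotheses of Theorem \ref{thm:KW}(b) with $F$ the identity. Every badly approximable number lies in $\DI_\vre(\TT)$ for some $\vre<1$ \cite{DS1}. Hence $\mu(\DI_\vre(\TT))>0$ for some $\vre<1$. So Theorems \ref{thm:constants} and \ref{thm:main} do not extend to all friendly measures in the sense of \cite{KLW}, or even to all self-conformal ones.

\subsection{Badly approximable systems with weights}
Given $\vt\in\fa^+$, a matrix $Y$ is badly approximable with weights proportional to $\vt$ exactly when the trajectory $\{g_{s\vt}\tau(Y)\Z^k:s>0\}$ is bounded; see \cite[\S4.5]{KW}. Corollary \ref{cor:dense} with $g_i=g_{i\vt}$ therefore gives the following.

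\begin{cor}
For any positive weights, the set of weighted badly approximable matrices is null for every admissible measure.
\end{cor}

\end{document}
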